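# Capacity, the Faber–Krahn deficit, and the whole Dirichlet spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Faber–Krahn deficit of an arbitrary open set up to dimensional constants. It is the least cost of obtaining the set from a ball by moving the boundary (measured in $H^{1/2}$), adding a set (measured by volume) and removing a set (measured by a capacity). We deduce that the deficit controls the relative error of all Dirichlet eigenvalues, uniformly in the index. We also obtain an optimal linear estimate for the heat trace and the optimal $L^p\to L^2$ estimate for the resolvent. The latter answers a question of Allen, Kriventsov and Neumayer.

## 1. Introduction

Let $n\ge2$, let $B$ be the unit ball of $\mathbb R^n$, and let $S=\partial B$. Throughout, $\Omega$ is an arbitrary open set with $|\Omega|=|B|$ and Dirichlet eigenvalues $\lambda_k(\Omega)$. Its Faber–Krahn deficit is
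$$\delta=1-\lambda_1(B)/\lambda_1(\Omega)\in[0,1).$$
We assume $\delta>0$, since otherwise $\Omega$ is a ball up to a set of capacity zero. Constants depend only on $n$ unless stated otherwise. Functions in $H^1_0$ are extended by zero.

### Known results

For convex $\Omega$, a theorem of Melas [16] gives $|\lambda_k(\Omega)/\lambda_k(B)-1|\le r(\delta)$ for all $k$, where $r(\delta)\to0$ as $\delta\to0$. Bertrand and Colbois [3] sought an analogue without convexity. Using a new capacity, they proved $|\lambda_k(\Omega)-\lambda_k(B)|\le C_k\delta^{1/(80n)}$ for $\delta<\delta_k$.

After an improvement in [15], Bucur, Lamboley, Nahon and Prunier [6] obtained, for small $\delta$,
$$|\lambda_k(\Omega)-\lambda_k(B)|\le Ck^{2+4/n}\sqrt\delta .$$
They left open the optimal power of $k$. They also proved estimates linear in $\delta$ for sums over a multiple eigenvalue of $B$, with a constant $k^{6+10/n}$ divided by a spectral gap. These bounds give no uniform control of the relative error.

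On the geometric side, Brasco, De Philippis and Velichkov [5] proved that $\delta$ controls the square of the Fraenkel asymmetry. Guerra, Machado and Ramos [10] made the constant computable. Allen, Kriventsov and Neumayer [1] added the squared distance between first eigenfunctions, and Fleschler, Tolsa and Villa [7] obtained a capacitary remainder. These estimates are one-sided: for the union of a large ball and a tiny one, each remainder is $O(\delta^2)$.

Finally, let $R_\Omega$ be the inverse of the Dirichlet Laplacian. Allen, Kriventsov and Neumayer [2] proved $\|R_\Omega-R_B\|_{L^\infty\to L^2}\le C\sqrt\delta$ after a translation. They asked whether $L^\infty$ can be replaced by $L^p$.

### New results

Fix a sufficiently small $\eta=\eta(n)>0$. Call $h:S\to\mathbb R$ *admissible* if $\|h\|_{W^{1,\infty}}\le\eta$, and put
$$U_h=\{r\omega:\ \omega\in S,\ 0\le r<1+h(\omega)\}.$$
For an open set $U$ and $A\subset U$, let $d_U=\operatorname{dist}(\cdot,U^c)$ and
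$$\operatorname{cap}_U(A)=\inf\int_U\big(\chi^2+d_U^2|\nabla\chi|^2\big).$$
The infimum is over $\chi\in H^1_{\rm loc}(U)$ with $0\le\chi\le1$ and $\chi=1$ quasi-everywhere (q.e.) on $A$. For smooth bounded connected $U$, Hardy's inequality shows that this is comparable to the capacity of [3]. Define
$$D(\Omega,h)=\|h\|_{H^{1/2}(S)}^2+|\Omega\setminus U_h|+\operatorname{cap}_{U_h}(U_h\setminus\Omega).$$

**Theorem 1.** *For every $\Omega$,*
$$c\,\delta\ \le\ \inf\{D(\Omega-x_0,h):\ x_0\in\mathbb R^n,\ h\text{ admissible}\}\ \le\ C\,\delta .$$

Since the estimate is two-sided, it cannot be improved except in its constants. It has the following explicit consequence, where Cap is the $H^1(\mathbb R^n)$ capacity.

**Corollary 2.** *After a translation of $\Omega$,*
$$\int_0^1\operatorname{Cap}(\overline B_{1-t}\setminus\Omega)\,t\,dt\le C\delta .$$

The next theorem gives the uniform estimate sought in [3].

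**Theorem 3.** *If $\delta\le\delta_0(n)$, then*
$$\sup_{k\ge1}\Big|\frac{\lambda_k(\Omega)}{\lambda_k(B)}-1\Big|\le C\Big(\delta\log\frac1\delta\Big)^{1/n}.\tag{1}$$
*Moreover, for every $k$,*
$$\Big|\frac{\lambda_k(\Omega)}{\lambda_k(B)}-1\Big|\le C\Big(\sqrt{\delta\log(1/\delta)}+k^{-1/n}\Big),\tag{2}$$
$$|\lambda_k(\Omega)-\lambda_k(B)|\le Ck^{\frac12+\frac1n}\sqrt{\delta\log(k+1)}.\tag{3}$$

In the plane, the exponent in (1) and the power of $k$ in (3) are optimal. In general the exponent in (1) cannot exceed $\min\{1/2,2/n\}$. We do not determine its exact value for $n\ge3$, nor whether the logarithms are needed.

Let $Z_\Omega(t)=\sum_ke^{-t\lambda_k(\Omega)}$. Luttinger's inequality [13] states that $Z_\Omega\le Z_B$. We prove an optimal reverse inequality.

**Theorem 4.** *For all $\Lambda,t>0$,*
$$\sum_k(\Lambda-\lambda_k(\Omega))_+\ge\sum_k(\Lambda-\lambda_k(B))_+-C\delta\Lambda^{1+n/2},\qquad Z_B(t)-Z_\Omega(t)\le C\delta\,t^{-n/2}.$$

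**Theorem 5.** *After a translation of $\Omega$, for every $p>2n/(n+2)$,*
$$\|R_\Omega-R_B\|_{L^p\to L^2}\le C_{n,p}\,\delta^\theta,\qquad\theta=\min\Big\{\frac12,\ \frac12+\frac2n-\frac1p\Big\}.$$
*The exponent $\theta$ is optimal.*

Thus the estimate of [2] holds for all $p>1$ when $n=2$, and down to the endpoint $p=n/2$ when $n\ge3$. In the $L^2$ operator norm the optimal rate is $\delta^{\min\{1/2,2/n\}}$.

### Results used

Besides standard Sobolev and elliptic theory, we use four facts. Let $(\phi_j)$ be an orthonormal eigenbasis of $B$, let $\mu_j=\lambda_j(B)^{1/2}$, and let $d=d_B$.

**(T1)** The Kohler-Jobin inequality [12]: the ball minimizes $T(\Omega)\lambda_1(\Omega)^{(n+2)/2}$, where $T(\Omega)=\int R_\Omega1$.

**(T2)** Non-sharp stability ([9]; see also [4]): $\inf_{x_0}|\Omega\,\triangle\,(B+x_0)|\le C\delta^{1/4}$.

**(T3)** The spectral cluster bounds of Sogge [18] and Xu [19]: for $m\ge0$, pointwise in $B$,
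$$\sum_{m\le\mu_j\le m+1}\big(|\nabla\phi_j|^2+(m+1)^2\phi_j^2+d^{-2}\phi_j^2\big)\le C(m+1)^{n+1}.$$
The bound on the last term follows from the gradient bound by integration along radii.

**(T4)** Weyl's law with remainder [17]: $\mu_k=c_nk^{1/n}+O(1)$.

The reduction to torsion follows [5], and the use of spherical harmonics goes back to Fuglede [8]. The main new step is Lemma 6, a version of Lipschitz truncation by maximal functions that also approximates the positivity set. It replaces the selection principle and free boundary regularity.

## 2. Lipschitz approximation

Put
$$q(x)=\begin{cases}(1-|x|^2)/2,&|x|\le1,\\ 1-|x|,&|x|\ge1,\end{cases}\qquad \xi=-\nabla q=\frac{x}{\max\{1,|x|\}}.$$
The field $\xi$ is 1-Lipschitz and $|\xi|\le1$.

**Lemma 6.** *For $0<L<1$ there are $\sigma,C_L>0$, depending on $n$ and $L$, with the following property. Let $0\le w\in H^1(\mathbb R^n)$ and $P=\{w>0\}$, and suppose that $\|w-q_+\|_1+|P\setminus B|\le\sigma$. Then there is $v:\mathbb R^n\to\mathbb R$ with $|v|\le L$ and $\operatorname{Lip}v\le L$ such that*
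$$|\{w\ne(q+v)_+\}|\le C_LX,\qquad X:=\int_P|\nabla(w-q)|^2.$$

*Proof.* Let $\varepsilon=L/1000$, $g=w-q$ and $E=1_P|\nabla g|$. We use the precise representative of $w$. In each direction, it is locally absolutely continuous on almost every line.

Call $e\in S$ *good at $x$* if $t\mapsto w(x+te)$ is locally absolutely continuous with derivative $e\cdot\nabla w$, and
$$\int_0^sE(x+te)\,dt\le\varepsilon s\qquad\text{for all }s>0.$$
By the one-dimensional maximal theorem, each $e$ is good outside a set of volume $C\varepsilon^{-2}X$. Fix a small $\kappa=\kappa(n,\varepsilon)>0$. Let $G$ be the set of points at which the bad directions have measure less than $\kappa$. Fubini's theorem gives $|G^c|\le C_LX$.

An oriented segment $[x,z]$ is *good* if its direction is good at $x$. If $x\in G$, then $[x,z]$ is good for all $z\in B_R(x)$ outside a set of volume $\kappa R^n$. A segment is *rising* if $q'\ge1/10$ along it, where primes denote arclength derivatives.

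On a good segment, $|g'|\le E$ a.e. where $w>0$, and $g'=-q'$ a.e. where $w=0$. Hence a good segment $[x,z]$ has these properties.

- (a) If $w>0$ on it, then $|g(z)-g(x)|\le\varepsilon|z-x|$.
- (b) If it is rising, then $g'\le E$, so $g(z)\le g(x)+\varepsilon|z-x|$.
- (c) If it is rising and $w(x)>0$, then $w>0$ on it. Indeed, a first zero at distance $t$ would give $0\ge w(x)+t/10-\varepsilon t$.
- (d) If its length is at most 4, then $|w(y)-w(y')|\le|y-y'|+4\varepsilon$ for any two of its points.

*Step 1: $G\cap P\subset B_3$.* Suppose $x\in G\cap P$ and $|x|\ge3$. For $z\in B_{1/10}(x-x/|x|)$, the segment $[x,z]$ is rising and avoids $B$. By (c), $|P\setminus B|\ge|B_{1/10}|-2^n\kappa$. This is impossible for small $\kappa$ and $\sigma$.

*Step 2: $g\ge-5\varepsilon$ on $G$, and $|g|\le5\varepsilon$ on $G\cap P$.* Outside $B$ we have $g\ge0$, so by Step 1 it suffices to consider $x\in G\cap B_3$. For small $\sigma$, we have $|g|\le\varepsilon$ on at least half of $B_\varepsilon$. For small $\kappa$, we can choose $z$ in this half with $[x,z]$ good.

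Since $w(z)\ge1/2-2\varepsilon$, property (d) gives $w>0$ on the part of the segment within distance $1/4$ of $z$. The remaining initial part, if any, is rising. Thus $g'\le E$ on the whole segment, and $g(x)\ge g(z)-4\varepsilon\ge-5\varepsilon$. If $w(x)>0$, then $w>0$ on the whole segment by (c), and (a) gives $|g(x)|\le5\varepsilon$.

*Step 3: for $x\in G\cap P$ and $y\in G$,*
$$g(x)\le g(y)+L|x-y|.\tag{4}$$
Let $r=|x-y|$. For $r\ge1/100$ this follows from Step 2, so assume $0<r<1/100$.

If $|x|\le1/2$, Step 2 gives $w(x),w(y)\ge1/3$. Choose $z\in B_r(x)$ with $[x,z]$ and $[y,z]$ good. By (d), $w$ is positive on both, and (a) gives (4).

If $|x|>1/2$, choose $z\in B_r(x-10r\,x/|x|)$ with both segments good. Their directions $e$ satisfy $-e\cdot x/|x|\ge0.9$, and they lie within distance $11r$ of $x$. So $q'\ge0.45-0.11$ on both, and both are rising. Apply (c) and (a) to $[x,z]$, and (b) to $[y,z]$:
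$$g(x)\le g(z)+11\varepsilon r\le g(y)+23\varepsilon r.$$

*Step 4.* Define
$$v(y)=\max\Big\{-5\varepsilon,\ \sup_{x\in G\cap P}\big(g(x)-L|x-y|\big)\Big\}.$$
Then $|v|\le5\varepsilon$ and $\operatorname{Lip}v\le L$. By Step 2 and (4), $v\le g$ on $G$, with equality on $G\cap P$. So $q+v=w$ on $G\cap P$, and $q+v\le0$ on $G\setminus P$. Hence $w=(q+v)_+$ on $G$. ∎

## 3. The deficit controls the geometry

We find a translation and an admissible $h$ with $D(\Omega,h)\le C\delta$. Since $D(\Omega,0)\le2|B|$, we may assume that $\delta$ is small. Here $o(1)$ denotes a quantity tending to zero with $\delta$, uniformly in $\Omega$.

**Centering.** Translate $\Omega$ so that $x_0=0$ maximizes $\int_\Omega e^{-|x-x_0|^2}dx$. Then
$$\int_\Omega xe^{-|x|^2}dx=0.\tag{5}$$
By maximality and (T2),
$$\int_{\Omega\triangle B}\big|e^{-|x|^2}-e^{-1}\big|=\int_Be^{-|x|^2}-\int_\Omega e^{-|x|^2}=o(1).$$
Hence $|\Omega\triangle B|=o(1)$.

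**An identity.** Let $w\in H^1_0(\Omega)$ solve $-\Delta w=n$. Then $0\le w\le C$, and $\{w>0\}=\Omega$ up to a null set. By (T1),
$$\delta_T:=\int_B|x|^2-n\int w=n^2\big(T(B)-T(\Omega)\big)\le C\delta .$$
Let $X=\int_\Omega|\nabla w+\xi|^2$. Expand the square and use
$$\int|\nabla w|^2=n\int w,\qquad\int\xi\cdot\nabla w=-\int w\operatorname{div}\xi,\qquad\int_\Omega|\xi|^2=\int_B|x|^2+2\int_{B\setminus\Omega}q.$$
This gives a variant of the classical relation between torsion and moment of inertia:
$$X=\delta_T+2\int_{B\setminus\Omega}q+2\int_{B^c}\Big(n-\frac{n-1}{|x|}\Big)w.\tag{6}$$
In particular $X=o(1)$. Also $\|\nabla(w-q_+)\|_2^2\le2X+2|\Omega\triangle B|$, so Poincaré's inequality on $\Omega\cup B$ gives $\|w-q_+\|_1=o(1)$.

**The graph.** Apply Lemma 6 with a small $L=L(n)\le1/10$. Put $w_0=(q+v)_+$ and $Z=\{w\ne w_0\}$, so that $|Z|\le CX$.

The function $q+v$ is at least $1/4$ on $B_{1/2}$. Outside $B_{1/2}$ its radial derivative is at most $-2/5$. Therefore $\{w_0>0\}=U_h$ with $\|h\|_{W^{1,\infty}}\le C_nL\le\eta$, and $w_0\asymp d_{U_h}$. Up to a null set, $\Omega\triangle U_h\subset Z$.

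Since $\nabla w=\nabla w_0$ a.e. outside $Z$, and $w_0$ and $v$ are Lipschitz,
$$\int_{U_h\setminus Z}|\nabla v|^2\le X,\qquad\int_{U_h}|\nabla v|^2+\int|\nabla(w-w_0)|^2\le CX.\tag{7}$$
Sobolev's inequality then gives
$$\|w-w_0\|_1\le C|Z|^{\frac12+\frac1n}\|\nabla(w-w_0)\|_2=o(X).\tag{8}$$

The function $\chi=(w_0-w)_+/w_0$ equals 1 q.e. on $U_h\setminus\Omega$ and vanishes outside $Z$. It satisfies $w_0|\nabla\chi|\le|\nabla(w-w_0)|+2\chi$. Hence $\operatorname{cap}_{U_h}(U_h\setminus\Omega)\le CX$.

On $\partial U_h$ we have $q=-v$. So $h(\omega)$ is a fixed Lipschitz function of $v((1+h(\omega))\omega)$. By (7) and the trace theorem, the Gagliardo seminorm satisfies $[h]^2_{H^{1/2}}\le CX$.

Next, $\big||U_h|-|B|\big|\le|Z|$ gives $|\int_Sh|\le CX+C_n\int_Sh^2$. As $|h|\le\eta$, the last term can be absorbed in Poincaré's inequality, and $\|h\|^2_{H^{1/2}}\le CX$. We have proved
$$D(\Omega,h)\le CX.\tag{9}$$
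It remains to show that $X\le C\delta_T$.

**Absorption.** Since $h$ is Lipschitz and small in $L^2$, we have $\|h\|_\infty=o(1)$. Likewise $\|v\|_{L^\infty(U_h)}=o(1)$, because $v$ is Lipschitz, satisfies (7), and is $o(1)$ on $\partial U_h$.

On $U_h\setminus\Omega$ we have $q=w_0-v\le|w-w_0|+o(1)$. By (8),
$$2\int_{B\setminus\Omega}q\le2\int_{B\setminus U_h}q+o(X)=\int_Sh_-^2+o(X).$$
Also $w_0(r\omega)\le(1+L)(1+h(\omega)-r)_+$. So by (8), the last term of (6) is at most $(1+L)\int_Sh_+^2+o(X)$. Therefore
$$X\le\delta_T+1.1\,\|h\|_2^2+o(X).\tag{10}$$

Expand $h=\sum_\ell h_\ell$ in spherical harmonics. We already know that $\|h_0\|_2\le CX$. By (5),
$$O(X)=\int_{U_h}xe^{-|x|^2}dx=e^{-1}\int_Sh(\omega)\,\omega\,d\omega+O(\|h\|_2^2),$$
so $\|h_1\|_2\le CX$ as well.

Fix an integer $N$ and consider the harmonic polynomial $u(r\omega)=\sum_{\ell=2}^Nr^\ell h_\ell(\omega)$. Put
$$Y=\sum_{\ell=2}^N\ell\|h_\ell\|_2^2=\int_B|\nabla u|^2=\int_Sh\,\partial_ru .$$
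Then $\|u\|_{C^2(B_2)}\le C_N\sqrt Y$. Since $u$ is harmonic, $\int\nabla w_0\cdot\nabla u=\int\nabla q_+\cdot\nabla u=0$. Hence
$$\int_{U_h}\nabla v\cdot\nabla u=\int_{U_h}\xi\cdot\nabla u-\int_B\xi\cdot\nabla u=Y+O_N(X\sqrt Y).$$
Split the left side over $U_h\setminus Z$ and $U_h\cap Z$. By the first inequality of (7), it is at most
$$\sqrt X\,\|\nabla u\|_{L^2(U_h)}+C_N|Z|\sqrt Y\le(1+o(1))\sqrt{XY}.$$
Thus $Y\le(1+o(1))X$ for fixed $N$. Choosing first $N$ large and then $\delta$ small, we obtain
$$\|h\|_2^2\le CX^2+\tfrac12Y+CX/N\le0.6\,X.$$
Now (10) gives $X\le4\delta_T$. With (9), this proves $D(\Omega,h)\le C\delta$. ∎

## 4. The geometry controls the deficit and the traces

### Three constructions

**Cutoff.** Let $O$ be open with $\operatorname{cap}_B(B\setminus O)\le\varepsilon$. Replacing a near minimizer $\chi$ by $(2\chi-1)_+$, we get a competitor with
$$|\Sigma|+\int_Bd^2|\nabla\chi|^2\le C\varepsilon,\qquad\Sigma=\{\chi>0\}.\tag{11}$$
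If $u\in H^1_0(B)$ and $u/d$ is bounded, then $(1-\chi)u$ lies in $H^1_0(B)$ and vanishes q.e. outside $O$. So it belongs to $H^1_0(O)$.

**Reflection.** Suppose $|O\setminus B|\le\varepsilon$ with $\varepsilon$ small, and let $z\in H^1_0(O\cup B)$. Set $z^*=z$ outside $B$, and $z^*(x)=(2|x|-1)_+\,z(x/|x|^2)$ in $B$. Then $z-z^*\in H^1_0(B)$. Also $z^*$ vanishes outside a set of volume at most $2\varepsilon$ that does not depend on $z$. Since $z$ vanishes on half of $B_2\setminus B$, Poincaré's inequality gives
$$\|\nabla z^*\|_t\le C\|\nabla z\|_{L^t(B^c)},\qquad1\le t\le2.\tag{12}$$

**Straightening.** Let $h$ be admissible, and let $D>0$ satisfy $D(\Omega,h)\le D$. Extend $h(\omega)\omega$ from $S$ by averaging at scale $\big|1-|x|\big|$ and cutting off. This standard extension is a field $V$ supported in $B_2$, with
$$\|V\|_{W^{1,\infty}}\le C\eta,\qquad\|V\|_{H^1}^2\le CD.$$
The map $\Phi=\mathrm{id}+V$ is bi-Lipschitz, $\Phi(B)=U_h$, and its Jacobian $J$ lies in $[1/2,2]$. Under $\Phi$, the Dirichlet form becomes $\int a\nabla u\cdot\nabla u$, where
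$$a=I+b+O(|\nabla V|^2),\quad b=(\operatorname{div}V)I-\nabla V-\nabla V^T,\quad J=1+\operatorname{div}V+O(|\nabla V|^2).$$
The set $O=\Phi^{-1}(\Omega)$ satisfies $|O\setminus B|+\operatorname{cap}_B(B\setminus O)\le CD$. Let $\chi$ be its cutoff (11). Since $|\Omega\triangle U_h|\le D$, we also have $|\int_Sh|\le CD$.

### Trial functions

Fix $\Lambda\ge\lambda_1(B)$ and consider all $j$ with $\mu_j^2\le\Lambda$. Put $\psi_j=((1-\chi)\phi_j)\circ\Phi^{-1}\in H^1_0(\Omega)$. Write
$$M=\Big(\int\psi_i\psi_j\Big)=I+M',\qquad A=\Big(\int\nabla\psi_i\cdot\nabla\psi_j\Big)=A_0+A',$$
where $A_0=\operatorname{diag}(\mu_j^2)$. Note that $0\le M\le2$. Decompose $M'=M_1+M_2$ and $A'=A_1+A_2$, where
$$(M_1)_{ij}=\int_B(\operatorname{div}V)\phi_i\phi_j,\qquad(A_1)_{ij}=\int_Bb\nabla\phi_i\cdot\nabla\phi_j .$$
As quadratic forms on the span of the $\phi_j$, both $\pm\Lambda M_2$ and $\pm A_2$ are bounded above by
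$$C\int_B\Big[(|\nabla V|^2+1_\Sigma)(|\nabla u|^2+\Lambda u^2)+u^2|\nabla\chi|^2\Big].$$
By (T3), their trace norms are at most $CD\Lambda^{1+n/2}$. Bessel's inequality for the orthonormal systems $(\phi_j)$ and $(\nabla\phi_j/\mu_j)$, together with (T3), gives
$$\Lambda^2\|M_1\|_{HS}^2+\|A_1\|_{HS}^2\le CD\Lambda^{2+n/2}.$$
The operator norms of $M'$, $M_1$ and $A_1/\Lambda$ are bounded. Writing $M'A'=M'A_2+M_2A_1+M_1A_1$, and similarly for $M'^2$, we find
$$|\operatorname{Tr}M'A'|+\Lambda\operatorname{Tr}M'^2\le CD\Lambda^{1+n/2}.\tag{13}$$

Rellich's identity reads $(A_1)_{jj}-\mu_j^2(M_1)_{jj}=-\int_Sh|\nabla\phi_j|^2$. By rotation invariance, $\sum_j|\nabla\phi_j|^2$ is constant on $S$, and by (T3) it is at most $C\Lambda^{1+n/2}$. Since $|\int_Sh|\le CD$,
$$|\operatorname{Tr}(A'-A_0M')|\le CD\Lambda^{1+n/2}.\tag{14}$$

**End of the proof of Theorem 1.** Take $\Lambda=\lambda_1(B)$. Then (14) gives $A_{11}-\lambda_1(B)M_{11}\le CD$. For small $D$ we have $M_{11}\ge1/2$, so $\delta\le CD$. For other $D$ this is trivial, because $\delta<1$. ∎

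From now on, $\Omega$ is translated and $h$ is chosen as in Section 3, and we take $D=C\delta$.

**Proof of Theorem 4.** Let $\Psi$ map the $j$th coordinate vector to $\psi_j\in L^2(\Omega)$. The operator $\gamma=\Psi(2-M)\Psi^*$ has the same nonzero eigenvalues as $M(2-M)$, so $0\le\gamma\le1$. The variational principle gives
$$\begin{aligned}\sum_k(\Lambda-\lambda_k(\Omega))_+&\ge\operatorname{Tr}\big[(2-M)(\Lambda M-A)\big]\\&=\operatorname{Tr}(\Lambda-A_0)-\operatorname{Tr}(A'-A_0M')-\Lambda\operatorname{Tr}M'^2+\operatorname{Tr}M'A'.\end{aligned}$$
The first claim follows from (13) and (14), and it is trivial for $\Lambda<\lambda_1(B)$. Integrating it against $t^2e^{-t\Lambda}d\Lambda$ gives the second. ∎

**Proof of Corollary 2.** Let $F=(\chi d+|V|)\circ\Phi^{-1}$, so that $\|F\|_{H^1}^2\le C\delta$. For q.e. $x=\Phi(y)\in B\setminus\Omega$,
$$1-|x|\le d(y)+|V(y)|=F(x).$$
Now apply Maz'ya's inequality $\int_0^\infty\operatorname{Cap}(\{F\ge t\})\,t\,dt\le C\|F\|_{H^1}^2$ (see [14]). ∎

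*Remark.* Suppose $\Omega$ has inradius $1-t$. If $n=2$ and $\Omega$ is simply connected, then $\overline B_{1-t/2}\setminus\Omega$ contains a continuum of diameter at least $t/2$. So $\delta\ge ct^2/\log(4/t)$. If $n\ge3$ and $\Omega$ is convex, the same set contains an $(n-1)$-disc of radius $\sqrt t/2$. So $\delta\ge ct^{(n+2)/2}$. The corresponding powers in the inequalities of Hansen and Nadirashvili [11] are $3$ and $(n+3)/2$.

## 5. All eigenvalues at once

We use a counting principle of Birman–Schwinger type. If a nonnegative quadratic form $W$ has trace $m$ relative to a positive definite form $Q$, then $W<Q$ on the nonzero vectors of a subspace of codimension at most $m$. Indeed, at most $m$ relative eigenvalues are $\ge1$.

**Lemma 7.** *There are $\varepsilon_0,C_0>0$ with the following property. Let $O$ be open with finite volume, and let $\nu_k=\lambda_k(O)^{1/2}$. For $0<\varepsilon\le\varepsilon_0$ and $0<\tau\le\mu_k/2$, put*
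$$m=\Big\lfloor C_0\,\varepsilon k\Big(\frac1\tau+\log\Big(2+\frac{\mu_k}{1+\tau}\Big)\Big)\Big\rfloor .$$

*(i) If $\operatorname{cap}_B(B\setminus O)\le\varepsilon$ and $m<k$, then $\nu_{k-m}\le\mu_k+\tau$.*

*(ii) If $|O\setminus B|\le\varepsilon$, then $\nu_{k+m}\ge\mu_k-\tau$.*

*Proof.* Write $\mu=\mu_k$, so that $\mu^n\asymp k$. For fixed $K$,
$$\sum_{0\le i\le K\mu}\frac1{\tau+i}\le\frac1\tau+C_K\log\Big(2+\frac\mu{1+\tau}\Big).$$

(i) Let $\nu=\mu+\tau$. The form $Q(u)=\int(\nu^2u^2-|\nabla u|^2)$ is positive definite on $\operatorname{span}(\phi_1,\dots,\phi_k)$. With $\chi$ as in (11),
$$Q((1-\chi)u)\ge Q(u)-W(u),\qquad W(u)=\int_\Sigma(|\nabla u|^2+\nu^2u^2)+2\int_B u^2|\nabla\chi|^2.$$
Group the frequencies in unit intervals. By (T3), the relative trace of $W$ is
$$\sum_{j\le k}\frac{W(\phi_j)}{\nu^2-\mu_j^2}\le C\varepsilon\mu^n\sum_{0\le i\le\mu}\frac1{\tau+i}.$$
Thus $Q((1-\chi)u)>0$ for all nonzero $u$ in a subspace of dimension at least $k-m$. The min-max principle gives (i).

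(ii) Let $\nu=\mu-\tau$ and $F=\operatorname{span}\{\phi_j:\mu_j\le K\mu\}$, where $K=K(n)$ will be large. Let $z\in H^1_0(O)$ be $L^2$-orthogonal to $\phi_1,\dots,\phi_{k-1}$. Write $z=u+y$, where $u\in F$ and $y$ is orthogonal to $F$ for the Dirichlet form. Then
$$\mathcal E(z):=\int_{B^c}|\nabla z|^2\le\|\nabla y\|_2^2.$$
Put $u_j=\int u\phi_j$ and $y_j=\int y\phi_j$. Minimizing $\mu_j^2u_j^2-\nu^2(u_j+y_j)^2$ over $u_j$ for each $j\ge k$ gives
$$\|\nabla z\|_2^2-\nu^2\|z\|_2^2\ge\|\nabla y\|_2^2-\nu^2\operatorname{dist}_{L^2}(y,F)^2-W(z),\tag{15}$$
where now
$$W(z)=\sum_{j\ge k,\ \mu_j\le K\mu}\frac{\nu^2\mu_j^2}{\mu_j^2-\nu^2}\,y_j^2 .$$

For $\phi_j\in F$, Green's formula gives $\mu_j^2y_j=-\int_Sz\,\partial_r\phi_j$. Integrating along exterior rays, we get
$$y_j^2\le\mu_j^{-4}\,\mathcal E(z)\int_{O\setminus B}|\nabla\phi_j(x/|x|)|^2dx.$$
Regard $W$ and $\mathcal E$ as forms in $z|_{B^c}$. By (T3), the trace of $W$ relative to $\mathcal E$ is at most $C_K\varepsilon\mu^n\sum_{0\le i\le K\mu}(\tau+i)^{-1}$. After imposing at most twice this many linear conditions, we have $W\le\mathcal E/2$.

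The reflections $z^*$ vanish outside a fixed set of volume at most $2\varepsilon$. On $L^2$ of this set, the Fourier form $\int_{|\zeta|\le K\mu}|\widehat{z^*}(\zeta)|^2d\zeta$ has trace at most $C\varepsilon(K\mu)^n$. After at most $C\varepsilon(K\mu)^n$ further conditions, this form is bounded by $\|z^*\|_2^2/2$. Plancherel's theorem then gives $\|z^*\|_2^2\le2(K\mu)^{-2}\|\nabla z^*\|_2^2$. Since $y-z^*\in H^1_0(B)$, (12) yields
$$\operatorname{dist}_{L^2}(y,F)\le\|z^*\|_2+\frac{\|\nabla(y-z^*)\|_2}{K\mu}\le\frac C{K\mu}\|\nabla y\|_2,$$
with $C$ independent of $K$. For large $K$, (15) is therefore nonnegative on a subspace of codimension at most $k-1+m$. This proves (ii). ∎

**Consequence.** For small $\varepsilon$, the capacity hypothesis in (i) implies $\nu_k/\mu_k\le1+C\beta_k$, and the hypothesis in (ii) implies $\nu_k/\mu_k\ge1-C\beta_k$. Here we may take
$$\beta_k=\varepsilon\log(1/\varepsilon)+k^{-1/n}\quad\text{for every }k,\tag{16}$$
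$$\beta_k=\varepsilon k^{1-1/n}\quad\text{if }\varepsilon k\log(k+1)\le c.\tag{17}$$
For (17), take $\tau=4C_0\varepsilon k$, which makes $m=0$.

For (16), use the lemma at an index $j$, with $\tau=1+\varepsilon\mu_j$. This is allowed because $\mu_1>2.4$. Then $m\le\sigma j$ with $\sigma=C\varepsilon\log(1/\varepsilon)\le1/2$. Take $j=\lceil k/(1-\sigma)\rceil$ in (i) and $j=\lfloor k/(1+\sigma)\rfloor$ in (ii), and apply (T4). The lower bound for $k=1$ is trivial.

**Proof of Theorem 3.** For $0\le\rho\le1/4$, we claim that
$$|\Omega\setminus B_{1+\rho}|+\operatorname{cap}_{B_{1-\rho}}(B_{1-\rho}\setminus\Omega)\le C\Big(\delta+\int_S(|h|-\rho)_+\Big).\tag{18}$$
The volume bound is clear. For the capacity, put $\tilde d=1-\rho-|x|$ and $\tilde h=(-h(x/|x|)-\rho)_+$, and define on $B_{1-\rho}$
$$\chi_1=\min\{1,(4\tilde h/\tilde d-1)_+\}.$$
This function is nonzero on a set of volume at most $4\int_S\tilde h$, and $\tilde d\,|\nabla\chi_1|\le C$. It equals 1 near $B_{1-\rho}\setminus U_h$. Where $\chi_1<1$ we have $1+h-|x|\ge\tilde d-\tilde h\ge\tilde d/2$, and hence $\tilde d\le Cd_{U_h}$. Taking the maximum of $\chi_1$ and a near minimizer for $\operatorname{cap}_{U_h}(U_h\setminus\Omega)$ proves (18).

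Apply the consequence above to $\Omega/(1\mp\rho)$. Whenever $\varepsilon$ is small and $\varepsilon\ge C\big(\delta+\int_S(|h|-\rho)_+\big)$, we obtain
$$|\lambda_k(\Omega)/\lambda_k(B)-1|\le C(\rho+\beta_k).\tag{19}$$

*Proof of (2).* Take $\rho=\sqrt{\delta\log(1/\delta)}$. Since $(|h|-\rho)_+\le h^2/\rho$, we may take $\varepsilon=C\delta/\rho$. Now use (16).

*Proof of (3).* Put $s=\sqrt{\delta k\log(k+1)}$. We must bound the relative error by $Ck^{-1/n}s$. If $s\ge c$, then $\log(1/\delta)\le C\log(k+1)$, and the bound follows from (2).

If $s$ is small, let $h^\flat=\sum_{\ell\le k^{1/n}}h_\ell$. The standard bound $\|h_\ell\|_\infty\le C(1+\ell)^{(n-2)/2}\|h_\ell\|_2$ and Cauchy–Schwarz give
$$\|h^\flat\|_\infty\le C\sqrt\delta\,\Big(\sum_{\ell\le k^{1/n}}(1+\ell)^{n-3}\Big)^{1/2}\le C_1k^{-1/n}s.$$
Also $\|h-h^\flat\|_2^2\le C\delta k^{-1/n}$. With $\rho=2C_1k^{-1/n}s$,
$$\int_S(|h|-\rho)_+\le\frac2\rho\|h-h^\flat\|_2^2\le\frac{C\delta}s.$$
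So we may take $\varepsilon=C\delta/s$. Then $\varepsilon k\log(k+1)=Cs$ is small, and (17) and (19) give the bound.

*Proof of (1).* Use (2) when $k\ge(\delta\log(1/\delta))^{-1}$, and (3) otherwise. ∎

## 6. The resolvent

We prove the estimate in Theorem 5. Constants may now depend on $p$. The resolvents are uniformly bounded from $L^p$ to $L^2$, so we may assume that $\delta$ is small.

Let $f,g$ vanish outside $\Omega\cup B$, with $\|f\|_p=\|g\|_2=1$. We must bound $\int g\,(R_\Omega f-R_Bf)$. Write $1/r_*=1/r+1/n$, and choose $r,s\in(2,\infty)$ as follows.

- If $n\ge3$, Hölder's inequality lets us assume $p\le n/2$. Take $r_*=p$ and $s_*=2$.
- If $n=2$, take $r>2$ with $r_*<p$, and let $1/s=1/2-1/r$. Then $s_*<2$.

In both cases
$$\theta=\Big(\frac12-\frac1r\Big)+\Big(\frac12-\frac1s\Big).$$
Put $u_f=R_Bf$ and $u_g=R_Bg$. Elliptic estimates in the ball give $\|\nabla u_f\|_r+\|\nabla u_g\|_s\le C$. We use $\Phi$, $a$ and $\chi$ from Section 4, and set $\psi_f=u_f\circ\Phi^{-1}$ and $\psi_g=u_g\circ\Phi^{-1}$. Steps 1–3 also hold with $(f,r)$ and $(g,s)$ interchanged.

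*Step 1: composition.* If $t\ge2$ and $\alpha=1-1/r-1/t\in(0,1/2]$, then
$$\Big|\int f\,(z-z\circ\Phi)\Big|\le C\delta^\alpha\|\nabla z\|_t .\tag{20}$$
Indeed, $y=z-z\circ\Phi$ is supported in $B_2$ and satisfies $\|\nabla y\|_t\le C\|\nabla z\|_t$. Also
$$|y(x)|\le|V(x)|\int_0^1|\nabla z(x+\tau V(x))|\,d\tau,$$
and the maps $\mathrm{id}+\tau V$ are uniformly bi-Lipschitz. For $n\ge3$, Sobolev's inequality for $V$ gives $\|y\|_m\le C\sqrt\delta\,\|\nabla z\|_t$, where $1/m=1/t+1/2-1/n$. The Gagliardo–Nirenberg inequality
$$\|y\|_{(r_*)'}\le C\|y\|_m^{2\alpha}\|\nabla y\|_t^{1-2\alpha}$$
then proves (20). For $n=2$, the bound on $\|y\|_m$ holds for every $m<t$. The same interpolation controls $y$ in every Lebesgue space with exponent below $(r_*)'$. This suffices because $p>r_*$.

*Step 2: the residual.* For $z\in H^1_0(\Omega\cup U_h)$, let $\ell_f(z)=\int fz-\int\nabla\psi_f\cdot\nabla z$. With $\bar z=z\circ\Phi$,
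$$\ell_f(z)=\int f(z-\bar z)+\int(I-a)\nabla u_f\cdot\nabla\bar z+\Big[\int f\bar z-\int\nabla u_f\cdot\nabla\bar z\Big].$$
Since $\|I-a\|_{1/\alpha}\le C\delta^\alpha$, the first two terms are bounded by $C\delta^\alpha\|\nabla z\|_t$.

The bracket vanishes when $\bar z\in H^1_0(B)$. So it is unchanged when $\bar z$ is replaced by its reflection $\bar z^*$. By Sobolev's inequality and (12), it is at most
$$C\|\nabla\bar z\|_{L^{r'}(B^c)}\le C\delta^{\frac12-\frac1r}\|\nabla z\|_2 .$$
Taking $t=2$, and then $t=s$ with $z=\psi_g$, we obtain
$$|\ell_f(z)|\le C\delta^{\frac12-\frac1r}\|\nabla z\|_2,\qquad|\ell_f(\psi_g)|\le C\delta^\theta.\tag{21}$$
The version of (20) for $g$, with $t=r$, gives $|\int g(\psi_f-u_f)|\le C\delta^\theta$.

*Step 3: approximation in $H^1_0(\Omega)$.* Let $\tau=\delta^{-1/r}$, and let $u^\tau$ be $u_f$ truncated to $[-\tau d,\tau d]$. Hardy's inequality gives $\|u_f/d\|_r\le C$, so $|\{u^\tau\ne u_f\}|\le C\delta$. Hence $(1-\chi)u^\tau-u_f$ vanishes outside a set of volume $C\delta$. On that set its gradient is at most $2|\nabla u_f|+\tau+\tau d|\nabla\chi|$. By (11) and Hölder's inequality, the function $\tilde\psi_f=((1-\chi)u^\tau)\circ\Phi^{-1}\in H^1_0(\Omega)$ satisfies
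$$\|\nabla(\tilde\psi_f-\psi_f)\|_2\le C\delta^{\frac12-\frac1r}.\tag{22}$$

*Step 4.* Let $e=R_\Omega f-\psi_f$. Then $\int\nabla e\cdot\nabla z=\ell_f(z)$ for all $z\in H^1_0(\Omega)$. Taking $z=R_\Omega f-\tilde\psi_f$ and using (21) and (22) gives $\|\nabla e\|_2\le C\delta^{1/2-1/r}$. Taking $z=\tilde\psi_g$ gives
$$\begin{aligned}\int g\,(R_\Omega f-R_Bf)={}&\int g(\psi_f-u_f)+\ell_f(\psi_g)+\ell_g(e)\\&+\int\nabla(\psi_g-\tilde\psi_g)\cdot\nabla e+\ell_f(\tilde\psi_g-\psi_g).\end{aligned}$$
The first two terms are $O(\delta^\theta)$ by Step 2. Each of the other three is $O(\delta^{1/2-1/r}\delta^{1/2-1/s})=O(\delta^\theta)$. ∎

## 7. Optimality

**Ellipsoids.** Take semi-axes $1+t,(1+t)^{-1},1,\dots,1$, so that $\delta\asymp t^2$. By Hadamard's formula, every eigenvalue $\lambda$ of $B$ of angular degree one splits, with extreme branches $\lambda(1\pm c_nt+o(t))$. Here $c_n>0$ does not depend on $\lambda$.

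So the exponent of $\delta$ in (1) and (3) cannot exceed $1/2$. Letting $t\to0$ for each such eigenvalue shows that the power of $k$ in (3) cannot be less than $2/n$. For $n=2$, both bounds match Theorem 3. The exponent $1/2$ in Theorem 5 is optimal already for $p=\infty$, by [2].

**Two balls.** Let $\Omega$ consist of two distant balls of radii $(1-\rho^n)^{1/n}$ and $\rho$. Then $\delta\asymp\rho^n$. If $f$ is the indicator of the small ball,
$$\|R_\Omega f\|_2/\|f\|_p\asymp\rho^{2+n/2-n/p}\asymp\delta^{1/2+2/n-1/p}.$$
If the comparison unit ball misses the small component, its resolvent annihilates $f$. Otherwise it misses the large component, and the resolvents differ by at least a constant. This completes the proof that $\theta$ is optimal.

The same sets limit the exponent in (1). The frequencies $\mu_j$ are the positive zeros of the Bessel functions $J_{\ell+n/2-1}$, $\ell\ge0$. Only $O(M^2)$ distinct values lie below $2M$. Hence some $\nu\in[M,2M]$ has distance at least $c/M$ from every $\mu_j$. Take $\rho=\mu_1/\nu$. Then $\nu^2=\lambda_k(\Omega)$ for some $k$, and
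$$|\lambda_k(\Omega)/\lambda_k(B)-1|\ge cM^{-2}\asymp\delta^{2/n}.$$

**A ball with dust.** Fix $\delta\le1/2$. Take $B_R$ with $R^2=1-\delta$, and restore the volume with many disjoint equal small balls. As their radius tends to zero, $Z_\Omega(t)\to Z_B(t/R^2)$. By Weyl's law, $Z_B(t)-Z_B(t/R^2)\ge c\,\delta\,t^{-n/2}$ for $0<t\le1$. So the heat trace bound in Theorem 4 is optimal in both $\delta$ and $t$ in this range.
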